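\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=3.4cm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sfb}{\mathsf{b}}
\newcommand{\sfc}{\mathsf{c}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sfl}{\mathsf{l}}
\newcommand{\sq}{\mathsf{q}}
\newcommand{\sr}{\mathsf{r}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\Q}{\mathbb{Q}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmq}[thm]{Remark}

\title{Simple amenable groups of asymptotic dimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

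\begin{abstract}
We construct infinite finitely generated simple amenable groups of finite asymptotic dimension. Our examples have asymptotic dimension one, and they are two-generated torsion groups of intermediate growth. They form continuum many quasi-isometry classes, and each of them contains every countable locally finite group. The construction is elementary: the groups are direct limits of groups commensurable with right-angled Coxeter groups.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Two ways of being small}

How small can the geometry of an infinite finitely generated simple group be? There are two well-known kinds of answer.

The first measures size by isoperimetry or volume. Juschenko and Monod \cite{JM} proved amenability of the finitely generated simple groups associated by Matui \cite{Mat} to minimal subshifts, and Nekrashevych \cite{Nek18} constructed simple torsion groups of intermediate growth (see also \cite{BNZ,Nek25}). These groups come from topological full groups. They contain direct products of arbitrarily many infinite finitely generated groups, so that, like the first Grigorchuk group \cite{Smi}, they have infinite asymptotic dimension.

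The second measures size by dimension. The simple lattices of Burger--Mozes \cite{BM} and Caprace--R\'emy \cite{CR} have finite asymptotic dimension. Le Boudec \cite{LB} reached the least possible value, namely one, with groups acting on a tree with almost prescribed local action. All these groups contain non-abelian free subgroups.

Erschler and Mitrofanov found an obstruction to being small in both ways. The Assouad--Nagata dimension is the variant of the asymptotic dimension in which the diameters of the covering sets must be bounded linearly in terms of the scale. They proved that an infinite finitely generated amenable group of finite Assouad--Nagata dimension has a finite index subgroup mapping onto $\mathbb{Z}$, and hence is not simple \cite{EM}. Our main result is that this obstruction disappears for the asymptotic dimension, even in dimension one.

\begin{thm}\label{thm-main}
There exists a two-generated simple torsion group of intermediate growth and of asymptotic dimension one.
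\end{thm}

Groups of subexponential growth are amenable, so we obtain:

\begin{cor}\label{cor-main}
There exist infinite finitely generated simple amenable groups of finite asymptotic dimension.
\end{cor}

To our knowledge no such group was known, in any dimension. The main difficulty is to produce covers of multiplicity two. In \cite{LB} they come from the action on the tree, and in a residually finite group one may try to lift them from finite quotients. A group as in Theorem \ref{thm-main} has no non-trivial finite quotient, and it has a fixed point whenever it acts on a tree \cite{Ser}.

Theorem \ref{thm-main} cannot be improved in the following two directions. The diameters in the covers cannot be linear in the scale, by \cite{EM}. The group cannot be finitely presented either, since finitely presented groups of asymptotic dimension one are virtually free \cite{FW,Gen}. (Without any condition on the dimension, an infinite finitely presented simple amenable group has recently been announced in \cite{OAI}.)

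\subsection{Subgroups and quasi-isometry classes}

The countable groups of asymptotic dimension zero are the locally finite ones \cite{BD}. All of them occur inside our examples, of which there are as many as possible.

\begin{thm}\label{thm-many}
There are continuum many pairwise non-quasi-isometric groups $G$ such that:
\begin{enumerate}[label=(\alph*)]
\item $G$ is a two-generated simple torsion group of intermediate growth;
\item $G$ has asymptotic dimension one;
\item every countable locally finite group embeds in $G$;
\item over $\Q$, the group $G$ has homological dimension one and cohomological dimension two.
\end{enumerate}
\end{thm}

The simple groups of asymptotic dimension one from \cite{LB} form a countable family. Uncountably many growth types of simple groups were obtained in \cite{Nek25}, and embeddings of countable locally finite groups into groups of intermediate growth are provided by \cite{BE}, in both cases with no bound on the dimension.

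\subsection{The construction}

To a finite set $\Omega$, whose elements we call \emph{strands}, we associate a group $\Gamma(\Omega)$. It is generated by the permutations of $\Omega$ and by involutions called \emph{crossings}. Each crossing involves two strands, and crossings with no strand in common commute. We then define a much larger set $Y$ lying over $\Omega$, and a morphism $\Gamma(\Omega)\to\Gamma(Y)$ that is surjective on derived subgroups. Our groups are the direct limits of these derived subgroups when the process is iterated.

The group $\Gamma(\Omega)$ acts on $Y$, and $Y$ contains several copies of a long tube. The crossings of $\Gamma(Y)$ record the passages of points through these tubes. The tubes are designed to have two properties.
\begin{itemize}
\item Any word moves few points through a tube, compared with its length. This gives subexponential growth, torsion and simplicity.
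\item A word whose crossings avoid some strand moves no point through a tube. So the elements of $\Gamma(\Omega)$ given by such words form a finite set in the limit.
\end{itemize}
To obtain a cover of multiplicity two, we follow one strand and record whether it lies near the middle of a tube or away from it. The limit group does not act on any set of strands, but a strand of a later level can stand in for a strand of an earlier one, with an error that does not affect this information.

Several ingredients are borrowed. The groups $\Gamma(\Omega)$ are variants of the virtual twin groups \cite{NNS}. Counting traverses of a segment in a Schreier graph, in order to get torsion and slow growth, is the method of \cite{Nek18,BNZ}, and Lemma \ref{lem-path} is a form of Grigorchuk's contraction argument \cite{Gri}. The proof of surjectivity uses a device familiar from branch groups (see for instance \cite{Seg}). The finiteness property above takes over the role played by locally finite vertex stabilizers in \cite{LB}. We give complete proofs of the forms of these ideas that we use.

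\subsection*{Organization of the paper}

Section \ref{sec-notation} fixes conventions. The groups $\Gamma(\Omega)$ and the tubes are introduced in Section \ref{sec-prelim}, and the direct system is built in Section \ref{sec-system}. Sections \ref{sec-simple}, \ref{sec-asdim} and \ref{sec-growth} deal with the simplicity, the asymptotic dimension and the growth of the limit. Section \ref{sec-further} treats the remaining properties and completes the proofs of the theorems.

\section{Notation and terminology}\label{sec-notation}

\subsection{Groups}

Groups act on the right, and $g^h=h^{-1}gh$. The cyclic group of order two is denoted $C_2$.

Let $F$ be a subset of a group $G$. An \emph{$F$-chain} is a sequence $g_0,\dots,g_k$ in $G$ such that $g_{p-1}^{-1}g_p\in F$ for all $p$. A finitely generated group $G$ has \emph{asymptotic dimension at most $d$} if, for every finite $F\subset G$, there are a coloring of $G$ with $d+1$ colors and a finite set $E\subset G$ such that $g_0^{-1}g_k\in E$ for every monochromatic $F$-chain. This is a rewording of the definition by uniformly bounded $r$-disjoint families \cite{BD}. An infinite finitely generated group has asymptotic dimension at least one.

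\subsection{Traverses}

Let $X$ be a finite set with two disjoint subsets $X^-$ and $X^+$, called its \emph{ends}. Let $u=g_1\cdots g_m$ be a word whose terms act as permutations of $X$. A \emph{segment} is a sequence $(x_p)$ in $X$, indexed by an interval $p_0\le p\le p_1$ with $0\le p_0<p_1\le m$, such that $x_p=x_{p-1}g_p$ for $p_0<p\le p_1$. The interval is part of the data, and we think of $p$ as time. A \emph{trajectory} is such a sequence indexed by all of $0\le p\le m$. There are $|X|$ trajectories, and every segment lies in exactly one.

A \emph{traverse} is a segment that starts in one end, finishes in the other end, and has no other term in an end. We write $N_X(u)$ for the number of traverses. Two different traverses on one trajectory overlap in at most one term. Hence \emph{a segment is contained in at most one traverse}.

\section{Preliminaries}\label{sec-prelim}

\subsection{Definitions}

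We fix a set of seven \emph{letters}
\[ S=\{\sa,\sfb,\sfc,\sq,\sfl,\sr,\se\}. \]
The letters $\sa,\sfb,\sfc$ will move points along paths, and $\sq$ inside a cube. The letters $\sfl$ and $\sr$ will attach the left and right ends of the tubes, and $\se$ will exchange points lying over different strands.

Let $\Omega$ be a finite set of \emph{strands}. We always assume that $|\Omega|\ge32$. A \emph{pair} is an ordered pair of distinct strands, and two pairs are \emph{disjoint} if they have no strand in common. Let $W(\Omega)$ be the right-angled Coxeter group with one generator $s_\alpha$ for each letter $s$ and each pair $\alpha$, and with relations
\[ s_\alpha^2=1,\qquad s_\alpha s'_\beta=s'_\beta s_\alpha\quad\text{for $s,s'\in S$ and $\alpha,\beta$ disjoint}. \]
We call the $s_\alpha$ \emph{crossings}, and we write $s_{ik}$ when $\alpha=(i,k)$. Set
\[ \Gamma(\Omega)=W(\Omega)\rtimes\Sym(\Omega),\qquad (s_\alpha)^\sigma=s_{\alpha\sigma}. \]
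This group acts on $\Omega$ through its quotient $\Sym(\Omega)$.

The \emph{generators} of $\Gamma(\Omega)$ are the crossings and the elements of $\Sym(\Omega)$. For a word $u$ in the generators, $|u|$ is the number of its terms that are crossings. For $g\in\Gamma(\Omega)$, we let $|g|$ be the least value of $|u|$ over the words $u$ representing $g$. Permutations can be pushed to the right, so for every $\ell\ge 0$
\begin{equation}\label{eq-count}
\#\{g\in\Gamma(\Omega):|g|\le\ell\}\le|\Omega|!\,\big(7|\Omega|^2\big)^{\ell}.
\end{equation}

For $I\subset\Omega$, let $W_I$ be the subgroup generated by the crossings whose two strands are in $I$, and let $\Gamma_I=W_I\,\Sym(I)$. When $I$ and $I'$ are disjoint, $\Gamma_I$ and $\Gamma_{I'}$ commute.

\begin{defi}
A strand $i$ is \emph{idle} for $g\in\Gamma(\Omega)$ if $g\in W_{\Omega\setminus\{i\}}\,\Sym(\Omega)$.
\end{defi}

All strands are idle for a permutation. A strand outside $I$ is idle for every element of $\Gamma_I$, and is fixed by it. Since $\sigma W_{\Omega\setminus\{i\sigma\}}\sigma^{-1}=W_{\Omega\setminus\{i\}}$, we have the following rule:
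\begin{equation}\label{eq-idle}
\text{if $i$ is idle for $g$ and $ig$ is idle for $h$, then $i$ is idle for $gh$.}
\end{equation}

\subsection{Generators}

The parities of the numbers of occurrences of the seven letters, together with the signature, define a surjective morphism $\Gamma(\Omega)\to C_2^8$. We denote its kernel by $\Lambda(\Omega)$.

\begin{lem}\label{lem-gen}
Let $w$ be a product of $14$ crossings on pairwise disjoint pairs, in which each letter occurs twice. Then $\Lambda(\Omega)$ is generated by $\Alt(\Omega)$ and $w$. Moreover $\Lambda(\Omega)$ is two-generated.
\end{lem}

\begin{proof}
Let $H=\langle\Alt(\Omega),w\rangle\le\Lambda(\Omega)$, and let $s_{ik}$ be a factor of $w$. Take a pair $(i',k')$ avoiding the $28$ strands of $w$, and let $\tau=(i\;i')(k\;k')$. Then $ww^\tau=s_{ik}s_{i'k'}$. Conjugating by $\Alt(\Omega)$, we get $s_\alpha s_\beta\in H$ for all $s\in S$ and all disjoint $\alpha,\beta$. The same follows for arbitrary $\alpha,\beta$, by using a third pair disjoint from both. Thus $H$ is generated by the $3$-cycles and the elements $s_\alpha s_\beta$. In particular it is normalized by $\Sym(\Omega)$.

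Let $h$ be a $3$-cycle or an element $s_\alpha s_\beta$, and let $s'_\gamma$ be a crossing. If $\delta$ is a pair avoiding the strands of $h$, then $s'_\gamma hs'_\gamma=(s'_\gamma s'_\delta)h(s'_\delta s'_\gamma)\in H$. So $H$ is normal in $\Gamma(\Omega)$. The image of $s_\alpha$ in $\Gamma(\Omega)/H$ does not depend on $\alpha$. This quotient is therefore generated by the images of seven crossings and one transposition, which we can choose on disjoint pairs. So it has order at most $2^8$, and $H=\Lambda(\Omega)$.

Finally let $\tau'$ be a $3$-cycle avoiding the strands of $w$. There is a cycle $\sigma$, of length $|\Omega|$ or $|\Omega|-1$, such that $\langle\sigma,\tau'\rangle=\Alt(\Omega)$. Since $\tau'$ and $w$ commute and have coprime orders, $\sigma$ and $\tau'w$ generate $\Lambda(\Omega)$.
\end{proof}

\begin{lem}\label{lem-normal}
The normal closure in $\Lambda(\Omega)$ of a non-trivial element of $\Alt(\Omega)$ is $\Lambda(\Omega)$. In particular $\Lambda(\Omega)$ is perfect, and it is the derived subgroup of $\Gamma(\Omega)$.
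\end{lem}

\begin{proof}
As $\Alt(\Omega)$ is simple, this normal closure $H$ is generated by the $\Lambda(\Omega)$-conjugacy class of a $3$-cycle. The centralizer of a $3$-cycle in $\Gamma(\Omega)$ maps onto $\Gamma(\Omega)/\Lambda(\Omega)$. So this class is a conjugacy class of $\Gamma(\Omega)$, and $H$ is normal in $\Gamma(\Omega)$. Hence $H$ contains $s_\alpha\tau^{-1}s_\alpha\tau=s_\alpha s_{\alpha\tau}$ for all $\tau\in\Alt(\Omega)$, and Lemma \ref{lem-gen} gives $H=\Lambda(\Omega)$. Thus $\Lambda(\Omega)$ is generated by perfect subgroups. Since $\Gamma(\Omega)/\Lambda(\Omega)$ is abelian, the second assertion follows.
\end{proof}

\subsection{Tubes}

We first construct paths that are hard to traverse. For a word $u$ in $1,\sa,\sfb,\sfc$, we write $|u|$ for the number of its terms different from $1$.

\begin{lem}\label{lem-path}
For every $j\ge0$ there is a path $Z_j$ with $2\cdot6^j$ vertices, with endpoints $z^-$ and $z^+$, and there are involutions $\sa,\sfb,\sfc$ (possibly trivial) of its vertex set, such that:
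\begin{enumerate}[label=(\alph*)]
\item $\sa,\sfb,\sfc$ move each vertex by distance at most one, and generate a transitive group;
\item $\sfb$ and $\sfc$ fix $z^-$ and $z^+$;
\item with $\{z^-\}$ and $\{z^+\}$ as ends, $N_{Z_j}(u)\le2(2/3)^j|u|$ for every word $u$ in $1,\sa,\sfb,\sfc$.
\end{enumerate}
\end{lem}

\begin{proof}
The path $Z_0$ has two vertices, exchanged by $\sa$ and fixed by $\sfb$ and $\sfc$. Suppose that $Z=Z_j$ has been constructed. For each of the three non-empty subsets $L$ of $\{\sfb,\sfc\}$, let $Z^L=Z\times\{0,1\}$. The letters act on the first coordinate, except that the letters of $L$ exchange $(z^+,0)$ and $(z^+,1)$. This is a path with endpoints $(z^-,0)$ and $(z^-,1)$, and the projection $Z^L\to Z$ is equivariant.

Fix a word $u$. Call \emph{excursion} a segment in $Z$ that starts and finishes at $z^-$ and has no other term equal to $z^-$. An excursion has two lifts to $Z^L$. They are traverses if and only if the number of steps of the excursion at which a letter of $L$ is applied to $z^+$ is odd, and all traverses of $Z^L$ arise in this way. For the three sets $L$, these numbers have the form $x$, $y$ and $x+y$. So at most two of them are odd, and none is odd if the excursion does not visit $z^+$. An excursion that visits $z^+$ contains two traverses of $Z$, and a traverse lies in at most one excursion. Consequently
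\[ \sum_L N_{Z^L}(u)\le4\cdot\#\{\text{excursions visiting }z^+\}\le2N_Z(u). \]

Let $Z_{j+1}$ be obtained by placing the three paths $Z^L$ one after the other, and letting $\sfb$ exchange the two vertices at each of the two junctions. Then (a) and (b) hold, and $|Z_{j+1}|=6|Z_j|$. A traverse of $Z_{j+1}$ contains a traverse of each $Z^L$, so
\[ N_{Z_{j+1}}(u)\le\min_L N_{Z^L}(u)\le\tfrac23N_{Z_j}(u).\qedhere \]
\end{proof}

We now place a copy of $Z_j$ over each strand, and attach a cube to it.

\begin{defi}
The \emph{tube} $T=T(\Omega,j)$ is the union of $\Omega\times Z_j$ and of $\{(i,B):i\in\Omega,\ B\subset\Omega\setminus\{i\}\}$, where $(i,z^+)$ is identified with $(i,\emptyset)$. Its ends $T^-$ and $T^+$ consist respectively of the points
\[ t_i^-=(i,z^-)\qquad\text{and}\qquad t_i^+=(i,\Omega\setminus\{i\}),\qquad i\in\Omega. \]
\end{defi}

The generators of $\Gamma(\Omega)$ act on $T$ as follows, all points not mentioned being fixed:
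\begin{itemize}
\item $\sigma\in\Sym(\Omega)$ sends $(i,z)$ to $(i\sigma,z)$ and $(i,B)$ to $(i\sigma,B\sigma)$;
\item for $s\in\{\sa,\sfb,\sfc\}$, the crossing $s_{ik}$ sends $(i,z)$ to $(i,zs)$;
\item $\sq_{ik}$ sends $(i,B)$ to $(i,B\triangle\{k\})$;
\item the crossings with letter $\sfl$, $\sr$ or $\se$ act trivially.
\end{itemize}
A crossing $s_{ik}$ only moves points over $i$, so this defines an action of $\Gamma(\Omega)$. The \emph{height} of $(i,z)$ is the distance from $z^-$ to $z$, and all points $(i,B)$ have the maximal height $2\cdot6^j-1$. Permutations preserve the height, and crossings change it by at most one.

\begin{lem}\label{lem-tube}
For every word $u$ in the generators of $\Gamma(\Omega)$, we have $N_T(u)\le2(2/3)^j|u|$.
\end{lem}

\begin{proof}
Write $u=g_1\cdots g_m$. For $i\in\Omega$, define a word $u^i$ with $m$ terms as follows. Its $p$-th term is $s$ if $g_p=s_{kl}$ with $s\in\{\sa,\sfb,\sfc\}$ and $k=ig_1\cdots g_{p-1}$, and it is $1$ otherwise. Each crossing of $u$ contributes to at most one of these words, so $\sum_i|u^i|\le|u|$.

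A traverse of $T$ contains a segment which joins the two extreme heights and takes neither of them in between. This segment lies in $\Omega\times Z_j$. If its trajectory starts over the strand $i$, then its second coordinates form a traverse of $Z_j$ for the word $u^i$. The strand $i$ and this traverse determine the segment, and hence the traverse of $T$. So $N_T(u)\le\sum_iN_{Z_j}(u^i)$, and Lemma \ref{lem-path} applies.
\end{proof}

\section{The direct system}\label{sec-system}

\subsection{The morphisms}\label{subsec-morphism}

Until \S\ref{subsec-limit} we fix $\Omega$ and an integer $j\ge|\Omega|$, and we write $T=T(\Omega,j)$ and $J=S\times\{1,2\}$.

Consider the Cayley tree of $\langle\sa\rangle*\langle\sfb\rangle*\langle\sfc\rangle=C_2*C_2*C_2$, and denote the identity vertex by $o$. Let $D$ be the vertex set of a subtree that contains the ball of radius $j$ around $o$ and is contained in the ball of radius $j+1$. A letter $s\in\{\sa,\sfb,\sfc\}$ acts on $D$ by right multiplication when the result is in $D$, and fixes the remaining vertices. We choose $28$ distinct vertices $v_\iota^-,v_\iota^+\in D$, where $\iota\in J$. Set
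\[ Y=(\Omega\times D)\sqcup(T\times J), \]
and let $\rho:Y\to\Omega$ be the natural projection. So $Y$ consists of a body $\Omega\times D$ and of $14$ copies of the tube. We record that
\begin{equation}\label{eq-size}
|T|\le3j6^j\qquad\text{and}\qquad14|\Omega|\le|Y|\le43j6^j\le8^j.
\end{equation}

To each generator $g$ of $\Gamma(\Omega)$ we associate a permutation $\pi(g)$ of $Y$. Again, points not mentioned are fixed.
\begin{itemize}
\item A permutation $\sigma$ acts on $T\times J$ through its action on $T$, and sends $(i,v)\in\Omega\times D$ to $(i\sigma,v)$.
\item For $s\in\{\sa,\sfb,\sfc,\sq\}$, the crossing $s_{ik}$ acts on $T\times J$ through its action on $T$. If $s\ne\sq$, it also sends $(i,v)$ to $(i,vs)$ for $v\in D$.
\item $\pi(\sfl_{ik})$ exchanges $(t_i^-,\iota)$ and $(i,v_\iota^-)$ for each $\iota\in J$.
\item $\pi(\sr_{ik})$ exchanges $(t_i^+,\iota)$ and $(i,v_\iota^+)$ for each $\iota\in J$.
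\item $\pi(\se_{ik})$ is the transposition of $(i,o)$ and $(k,o)$.
\end{itemize}

We now regard $Y$ as a set of strands. For $t\in T$ and $s\in S$, let $\alpha(t,s)$ be the pair $\big((t,(s,1)),(t,(s,2))\big)$. For $t\in T$ and $A\subset T$, define elements of $W(Y)$ by
\[ \kappa_t=\prod_{s\in S}s_{\alpha(t,s)}\in W_{\{t\}\times J},\qquad\kappa_A=\prod_{t\in A}\kappa_t. \]
The pairs $\alpha(t,s)$ are pairwise disjoint. So the $\kappa_t$ are commuting involutions, and we have $\kappa_A\kappa_{A'}=\kappa_{A\triangle A'}$ and $|\kappa_A|\le7|A|$. We define $\varphi$ on the generators of $\Gamma(\Omega)$ by
\[ \varphi(\sr_{ik})=\kappa_{t_i^+}\,\pi(\sr_{ik})\,\kappa_{t_i^+},\qquad\varphi(g)=\pi(g)\quad\text{for all other generators }g. \]

\begin{prop}\label{prop-morphism}
The map $\varphi$ extends to a morphism $\Gamma(\Omega)\to\Gamma(Y)$, and:
\begin{enumerate}[label=(\alph*)]
\item $\varphi$ embeds $\Sym(\Omega)$ in $\Sym(Y)$, and $\rho$ is $\Sym(\Omega)$-equivariant;
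\item $|\varphi(g)|\le14|g|$ for all $g$;
\item $\varphi(\Lambda(\Omega))=\Lambda(Y)$.
\end{enumerate}
\end{prop}

\begin{proof}
On $\Sym(\Omega)$, the map $\varphi$ is an action on $Y$ that lifts the action on $\Omega$. By construction each $\varphi(s_\alpha)$ is an involution, and $\varphi(s_\alpha)^{\varphi(\sigma)}=\varphi(s_{\alpha\sigma})$. Moreover
\begin{equation}\label{eq-support}
\varphi(s_{ik})\in\Gamma_{\rho^{-1}(\{i,k\})},
\end{equation}
so crossings on disjoint pairs have commuting images. Hence $\varphi$ extends to a morphism, and (a) and (b) are clear.

Let $H$ be the image of $\varphi$. For a fixed $i$, the permutations $\pi(s_{ik})$ with $s\in\{\sa,\sfb,\sfc,\sq,\sfl\}$ and $k\ne i$ generate a subgroup of $H$ that is transitive on $\rho^{-1}(i)$ and fixes all other points. Conjugating $\pi(\se_{ik})$ by this subgroup, we see that $H$ contains the transposition of $y$ and $(k,o)$ whenever $\rho(y)\ne k$. These transpositions are the edges of a connected graph on $Y$, so $H$ contains $\Sym(Y)$.

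It follows that $H$ contains
\[ \varphi(\sr_{ik})\,\pi(\sr_{ik})=\kappa_{t_i^+}\cdot(\kappa_{t_i^+})^{\pi(\sr_{ik})}. \]
The strands of the first factor lie in $T\times J$ and those of the second lie in $\Omega\times D$. So this element is as in Lemma \ref{lem-gen}, and $H$ contains $\Lambda(Y)$. By Lemma \ref{lem-normal} we get $\varphi(\Lambda(\Omega))=[H,H]=\Lambda(Y)$.
\end{proof}

For every $g\in\Gamma(\Omega)$ we denote by $\pi(g)$ the image of $\varphi(g)$ in $\Sym(Y)$. This agrees with the previous notation on generators.

\subsection{Moving the cut}

A \emph{cut} is a subset $A\subset T$ that contains $T^+$ and is disjoint from $T^-$. The morphism $\varphi$ creates crossings when points pass through the right ends of the tubes. The following identity says that, after conjugation by $\kappa_A$, crossings are instead created when points enter or leave $A\times J$.

\begin{lem}\label{lem-cut}
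Let $g$ be a generator of $\Gamma(\Omega)$, let $A$ be a cut, and let $A'\subset T$. Then
\[ \kappa_A\,\varphi(g)\,\kappa_{A'}=\pi(g)\,\kappa_{Ag\triangle A'}. \]
\end{lem}

\begin{proof}
It is enough to prove that $\kappa_A\varphi(g)=\pi(g)\kappa_{Ag}$. Assume first that $g$ is not a crossing with letter $\sr$, so that $\varphi(g)=\pi(g)$. Then $(t,\iota)\pi(g)=(tg,\iota)$ for all $t\in A$ and $\iota\in J$; for the letter $\sfl$ this holds because $A\cap T^-=\emptyset$. Hence $(\kappa_A)^{\pi(g)}=\kappa_{Ag}$.

Now let $g=\sr_{ik}$ and $t=t_i^+$. We have $t\in A$ and $Ag=A$, and $\pi(g)$ fixes $(A\setminus\{t\})\times J$ pointwise. Therefore
\[ \kappa_A\varphi(g)=\kappa_{A\setminus\{t\}}\,\pi(g)\,\kappa_t=\pi(g)\,\kappa_{A\setminus\{t\}}\kappa_t=\pi(g)\kappa_A.\qedhere \]
\end{proof}

\begin{prop}\label{prop-key}
The morphism $\varphi$ has the following properties.
\begin{enumerate}[label=(\alph*)]
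\item For every $k\in\Omega$, the group $\varphi(W_{\Omega\setminus\{k\}})$ is finite. In particular, the set of elements of $\Gamma(\Omega)$ having an idle strand has finite image under $\varphi$.
\item If $2(2/3)^j|g|<1$, then $\varphi(g)$ is conjugate to $\pi(g)$ in $\Gamma(Y)$.
\item For every $g\in\Gamma(\Omega)$, we have $|\varphi(g)|\le14(2/3)^j|g|+21|T|$.
\end{enumerate}
\end{prop}

\begin{proof}
(a). The set $A=\{(i,B):k\in B\}\cup\{t_k^+\}$ is a cut. It is preserved by every crossing $g$ that does not involve $k$, so $\kappa_A\varphi(g)\kappa_A=\pi(g)$ for these crossings by Lemma \ref{lem-cut}. Hence $\kappa_A$ conjugates $\varphi(W_{\Omega\setminus\{k\}})$ into $\Sym(Y)$.

\smallskip
For the other two statements, let $u=g_1\cdots g_m$ be a non-empty word representing $g$ with $|u|=|g|$. For any cuts $A_0,\dots,A_m$, Lemma \ref{lem-cut} gives
\begin{equation}\label{eq-telescope}
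\kappa_{A_0}\,\varphi(g)\,\kappa_{A_m}=\prod_{p=1}^m\pi(g_p)\,\kappa_{A_{p-1}g_p\triangle A_p}.
\end{equation}

(b). We claim that no power of $u$ has a traverse in $T$. Indeed, if $u^r$ had one, then by shifting it in time by multiples of $m$ we would get $N_T(u^{r+R})\ge R$ for all $R$. Lemma \ref{lem-tube} would give $R\le2(2/3)^j|g|(r+R)$, which fails for large $R$.

Follow the points of $T$ under the infinite word $uuu\cdots$. Each trajectory is periodic, and by the claim it does not visit both ends. Let $A_p$ be the set of positions at time $p$ of the trajectories that visit $T^+$. Then $A_p$ is a cut, $A_{p-1}g_p=A_p$, and $A_m=A_0$ by periodicity. So \eqref{eq-telescope} reads $\kappa_{A_0}\varphi(g)\kappa_{A_0}=\pi(g)$.

\smallskip
(c). Say that a trajectory of $u$ is \emph{positive at time $p$} if it has visited an end at some time $p'\le p$, and the last such visit was to $T^+$. Let $A_p$ be the set of positions at time $p$ of the trajectories that are positive at time $p$. This is a cut. The elements of $A_{p-1}g_p\triangle A_p$ correspond to the trajectories whose status changes at time $p$. The status of a trajectory can only change at its first visit to an end, or when it completes a traverse. Hence
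\[ \sum_{p=1}^m|A_{p-1}g_p\triangle A_p|\le|T|+N_T(u). \]
By \eqref{eq-telescope} we get $|\varphi(g)|\le7\big(N_T(u)+3|T|\big)$, and we conclude with Lemma \ref{lem-tube}.
\end{proof}

\subsection{Idle strands}

Because of the letter $\se$, the projection $\rho$ is not $\Gamma(\Omega)$-equivariant. This is what destroys the finite quotients in the limit. Equivariance nevertheless holds along idle strands.

\begin{lem}\label{lem-inherit}
Let $y\in Y$ and $g\in\Gamma(\Omega)$. If $\rho(y)$ is idle for $g$, then $y$ is idle for $\varphi(g)$, and $\rho(y\varphi(g))=\rho(y)g$.
\end{lem}

\begin{proof}
Let $i=\rho(y)$, and write $g=w\sigma$ with $w\in W_{\Omega\setminus\{i\}}$ and $\sigma\in\Sym(\Omega)$. By \eqref{eq-support}, the element $\varphi(w)$ lies in $\Gamma_{Y\setminus\rho^{-1}(i)}$. So $y$ is idle for $\varphi(w)$ and is fixed by it. Both statements now follow from Proposition \ref{prop-morphism}(a).
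\end{proof}

Let $M=6^j-1$, so that heights in $T$ range from $0$ to $2M+1$. We define the \emph{depth} $\theta:Y\to\{0,\dots,M\}$ by $\theta=0$ on $\Omega\times D$, and
\[ \theta(t,\iota)=\min(h,\,2M+1-h)\quad\text{if $t$ has height $h$}. \]
It is preserved by $\pi(\Sym(\Omega))$, and $\pi(s_\alpha)$ changes it by at most one. Let $A^*$ be the cut consisting of the points of height at least $M+1$, and write $\kappa=\kappa_{A^*}$.

\begin{lem}\label{lem-depth}
Let $y\in Y$ and $g\in\Gamma(\Omega)$.
\begin{enumerate}[label=(\alph*)]
\item If $\theta(y)\ge|g|$, then $y$ is idle for $\varphi(g)$.
\item If $\theta(y)\le M-|g|$, then $y$ is idle for $\kappa\varphi(g)\kappa$.
\end{enumerate}
\end{lem}

\begin{proof}
For $\sigma\in\Sym(\Omega)$ we have $\varphi(\sigma)=\kappa\varphi(\sigma)\kappa=\pi(\sigma)$, and all strands are idle for this element.

Consider a crossing $s_\alpha$. The element $\varphi(s_\alpha)$ is either a permutation or lies in $\Gamma_{\theta^{-1}(0)}$. So all strands of positive depth are idle for it. Next, Lemma \ref{lem-cut} gives $\kappa\varphi(s_\alpha)\kappa=\pi(s_\alpha)\kappa_E$, where $E=A^*s_\alpha\triangle A^*$ consists of points of height $M$ or $M+1$. This element is an involution, so it is also equal to $\kappa_E\pi(s_\alpha)$. Hence all strands of depth less than $M$ are idle for it.

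Now write $g$ as a word with $|g|$ crossings, and follow $y$ along this word under $\pi$. Just before each crossing, the depth differs from $\theta(y)$ by at most $|g|-1$. So it is positive in case (a), and less than $M$ in case (b). The result follows from \eqref{eq-idle}.
\end{proof}

\subsection{The groups \texorpdfstring{$G(\bj)$}{G(j)}}\label{subsec-limit}

We now iterate the construction, starting from a set $\Omega_0$ with $32$ elements. Given $\Omega_n$, choose any integer $j_n\ge|\Omega_n|$. Let $\Omega_{n+1}$ be the set $Y$ of \S\ref{subsec-morphism} associated to $\Omega_n$ and $j_n$, and let $\varphi_n:\Gamma(\Omega_n)\to\Gamma(\Omega_{n+1})$ be the corresponding morphism. By \eqref{eq-size} we have $j_n\ge|\Omega_n|\ge14^n$.

At step $n$ the cardinality of $D$ can take any of $3\cdot2^{j_n}+1$ consecutive values. We use this freedom to make the integer $|\Omega_{n+1}|/|\Omega_n|$ divisible by $n+1$, so that $n!$ divides $|\Omega_n|$. The set $D$ and its marked vertices are chosen by some fixed algorithmic rule, so the first $n$ steps depend only on $j_0,\dots,j_{n-1}$. We call a sequence $\bj=(j_n)$ obtained in this way \emph{admissible}. The simplest example is given by $j_n=|\Omega_n|$.

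\begin{defi}
For an admissible sequence $\bj$, the group $G=G(\bj)$ is the direct limit of the groups $\Lambda_n=\Lambda(\Omega_n)$ under the morphisms $\varphi_n$.
\end{defi}

By Proposition \ref{prop-morphism} the maps $\Lambda_n\to G$ are surjective. Each $\varphi_n$ embeds $\Alt(\Omega_n)$ in $\Alt(\Omega_{n+1})$, so all the groups $\Alt(\Omega_n)$ embed in $G$. In particular $G$ is infinite.

We fix a generating pair of $\Lambda_0$, given by Lemma \ref{lem-gen}. \emph{Word length} in $\Lambda_n$ and in $G$ will refer to the images of this pair. Let $\lambda$ be the larger value of $|\cdot|$ on these two elements. If $g\in\Lambda_n$ has word length at most $R$, then Proposition \ref{prop-morphism}(b) gives
\begin{equation}\label{eq-length}
|g|\le14^n\lambda R\le\lambda j_nR.
\end{equation}

\section{Simplicity}\label{sec-simple}

\begin{thm}\label{thm-simple}
For every admissible sequence $\bj$, the group $G(\bj)$ is an infinite two-generated simple torsion group.
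\end{thm}

\begin{proof}
Let $g$ be a non-trivial element of $G$. Lift it to $g_0\in\Lambda_0$, and let $g_n$ be the image of $g_0$ in $\Lambda_n$. By \eqref{eq-length} there is $n$ such that $2(2/3)^{j_n}|g_n|<1$. By Proposition \ref{prop-key}(b), the element $g_{n+1}$ is conjugate in $\Gamma(\Omega_{n+1})$ to a permutation $\sigma$. So $g$ has finite order.

Since $\Lambda_{n+1}$ is normal in $\Gamma(\Omega_{n+1})$, the permutation $\sigma$ lies in $\Lambda_{n+1}\cap\Sym(\Omega_{n+1})=\Alt(\Omega_{n+1})$. It is non-trivial because $g$ is. By Lemma \ref{lem-normal}, it normally generates $\Lambda_{n+1}$. So does $g_{n+1}$, which is the image of $\sigma$ under an automorphism of $\Lambda_{n+1}$. Therefore $g$ normally generates $G$.
\end{proof}

\begin{rmq}
The proof shows that a word represents the identity of $G$ if and only if it acts trivially on $\Omega_{n+1}$, for an index $n$ determined by its length. So $G(\bj)$ has solvable word problem when $\bj$ is computable, for example when $j_n=|\Omega_n|$.
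\end{rmq}

\section{Asymptotic dimension}\label{sec-asdim}

We color the groups $\Lambda_m$ for large $m$, and then pass to the limit. The point is that, at a given scale, the bound on monochromatic chains does not depend on $m$.

\begin{thm}\label{thm-asdim}
For every admissible sequence $\bj$, the group $G(\bj)$ has asymptotic dimension one.
\end{thm}

\begin{proof}
As $G$ is infinite and finitely generated, only the upper bound needs a proof. Let $R\ge1$. Choose $n$ such that $\lambda j_nR\le M/2$, where $M=6^{j_n}-1$. We use the notation $Y=\Omega_{n+1}$, $\theta$ and $\kappa$ of Section \ref{sec-system} for the morphism $\varphi_n$. Let $F$ be the ball of radius $R$ in $\Lambda_{n+1}=\Lambda(Y)$. It is the image under $\varphi_n$ of the ball of radius $R$ in $\Lambda_n$. So by \eqref{eq-length} and Lemma \ref{lem-depth}, for all $f\in F$ and $y\in Y$ we have
\begin{equation}\label{eq-alternative}
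\begin{aligned}
\theta(y)\ge M/2&\ \Longrightarrow\ y\text{ is idle for }f,\\
\theta(y)<M/2&\ \Longrightarrow\ y\text{ is idle for }\kappa f\kappa.
\end{aligned}
\end{equation}
Let $E_0$ be the set of elements of $\Gamma(Y)$ that have an idle strand, and let
\[ E=(E_0\cup\kappa E_0\kappa)\cap\Lambda(Y). \]
By Proposition \ref{prop-key}(a) applied to $\varphi_{n+1}$, the set $\varphi_{n+1}(E)$ is finite. Hence $E$ has finite image in $G$.

\medskip\noindent\emph{Step 1: lifting the depth.}
Let $m>n+1$. Denote by $\psi_m:\Gamma(Y)\to\Gamma(\Omega_m)$ and $\rho_m:\Omega_m\to Y$ the compositions of the maps $\varphi$ and $\rho$ of the intermediate levels. We let $\Gamma(Y)$ act on $\Omega_m$ through $\psi_m$. Repeated use of Lemma \ref{lem-inherit} shows that, for $\omega\in\Omega_m$ and $g\in\Gamma(Y)$,
\begin{equation}\label{eq-follow}
\rho_m(\omega)\text{ is idle for }g\ \Longrightarrow\ \rho_m(\omega g)=\rho_m(\omega)g.
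\end{equation}

We claim that the function $\theta_m=\theta\circ\rho_m$ on $\Omega_m$ is invariant under $\kappa$. It suffices to consider one factor $\kappa_t$. Every $y\notin\{t\}\times J$ is idle for $\kappa_t$ and fixed by it, so $\kappa_t$ preserves the fiber $\rho_m^{-1}(y)$ by \eqref{eq-follow}. Being a permutation of $\Omega_m$, it also preserves the remaining set $\rho_m^{-1}(\{t\}\times J)$. The function $\theta_m$ is constant on each of these sets, which proves the claim.

\medskip\noindent\emph{Step 2: a coloring at level $m$.}
Fix $\omega\in\Omega_m$. Define a coloring $\chi_m$ of $\Lambda(Y)$ by declaring $g$ red if $\theta_m(\omega g)\ge M/2$, and blue otherwise. It is constant on the cosets of $K_m=\Lambda(Y)\cap\ker\psi_m$. Let $g_0,\dots,g_k$ be a monochromatic $F$-chain, and put $f_p=g_{p-1}^{-1}g_p$. We show that $g_0^{-1}g_k\in E$.

If the chain is red, let $y_p=\rho_m(\omega g_p)$. By \eqref{eq-alternative} the strand $y_{p-1}$ is idle for $f_p$, and then $y_p=y_{p-1}f_p$ by \eqref{eq-follow}. By \eqref{eq-idle}, the strand $y_0$ is idle for $f_1\cdots f_k=g_0^{-1}g_k$.

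If the chain is blue, let $y_p=\rho_m(\omega g_p\kappa)$. By Step 1 we have $\theta(y_p)=\theta_m(\omega g_p)<M/2$. So $y_{p-1}$ is idle for $\kappa f_p\kappa$. Since $\omega g_p\kappa=(\omega g_{p-1}\kappa)(\kappa f_p\kappa)$, we get $y_p=y_{p-1}\kappa f_p\kappa$ from \eqref{eq-follow}. By \eqref{eq-idle}, the strand $y_0$ is idle for $\kappa g_0^{-1}g_k\kappa$. In both cases $g_0^{-1}g_k\in E$.

\medskip\noindent\emph{Step 3: passing to the limit.}
A subsequence of $(\chi_m)$ converges pointwise to a coloring $\chi$ of the countable set $\Lambda(Y)$. The groups $K_m$ increase, and their union is the kernel of $\Lambda(Y)\to G$. So $\chi$ is constant on the cosets of this kernel, and it defines a coloring of $G$ with two colors.

A monochromatic chain in $G$ with steps of word length at most $R$ lifts to an $F$-chain $g_0,\dots,g_k$ that is monochromatic for $\chi$. Being finite, this chain is monochromatic for some $\chi_m$, and so $g_0^{-1}g_k\in E$. Since $E$ has finite image in $G$ and $R$ was arbitrary, $G$ has asymptotic dimension at most one.
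\end{proof}

\begin{rmq}
A product of two infinite finitely generated groups contains a quasi-isometric copy of a quadrant, so it has asymptotic dimension at least two. Hence $G(\bj)$ contains no such product, in contrast with the groups of \cite{JM,Nek18}.
\end{rmq}

\section{Growth}\label{sec-growth}

Let $\gamma_\bj(R)$ be the number of elements of $G(\bj)$ of word length at most $R$.

\subsection{An upper bound}

\begin{prop}\label{prop-upper}
There is a constant $C$ such that, for every admissible sequence $\bj$, every term $j$ of $\bj$ and every $R\ge0$,
\[ \log\gamma_\bj(R)\le Cj^2\big((2/3)^jR+6^j\big). \]
\end{prop}

\begin{proof}
Let $j=j_n$, $T=T(\Omega_n,j)$ and $Y=\Omega_{n+1}$. By \eqref{eq-length} and Proposition \ref{prop-key}(c), every $g\in\Lambda_{n+1}$ of word length at most $R$ satisfies $|g|\le14\lambda j(2/3)^jR+21|T|$. Since $G$ is a quotient of $\Lambda_{n+1}$, it follows from \eqref{eq-count} that
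\[ \log\gamma_\bj(R)\le|Y|\log|Y|+\big(14\lambda j(2/3)^jR+21|T|\big)\log(7|Y|^2). \]
By \eqref{eq-size} we have $|T|\le|Y|\le43j6^j$ and $\log(7|Y|^2)\le5j$, which gives the result.
\end{proof}

\begin{cor}\label{cor-growth}
The group $G(\bj)$ has intermediate growth, and in particular it is amenable.
\end{cor}

\begin{proof}
For every $n$ we have $\limsup_R\frac1R\log\gamma_\bj(R)\le Cj_n^2(2/3)^{j_n}$, and the right side tends to zero. So the growth is subexponential. An infinite simple group is not virtually nilpotent, so the growth is not polynomial by Gromov's theorem \cite{Gro}.
\end{proof}

\subsection{Quasi-isometry classes}

As in \cite{Gri}, we distinguish groups by making their growth oscillate.

\begin{lem}\label{lem-lower}
For every $n$ there is an integer $c_n$, depending only on $j_0,\dots,j_{n-1}$, such that $\gamma_\bj(c_nj_n)\ge2^{j_n}$.
\end{lem}

\begin{proof}
Fix disjoint pairs $\alpha=(i,k)$ and $\beta$ in $\Omega_n$. Let $c_n$ be the largest word length in $\Lambda_n$ of the three elements $s_\alpha s_\beta$, where $s\in\{\sa,\sfb,\sfc\}$. Their images under $\varphi_n$ lie in $\Alt(\Omega_{n+1})$, which embeds in $G$, and they act on $\{i\}\times D$ as $\sa,\sfb,\sfc$. Since $D$ contains the ball of radius $j_n$, the $3\cdot2^{j_n-1}$ reduced words of length $j_n$ in these three elements send $(i,o)$ to distinct points.
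\end{proof}

\begin{prop}\label{prop-continuum}
The groups $G(\bj)$ form continuum many quasi-isometry classes.
\end{prop}

\begin{proof}
We attach an integer $j(\xi)$ to every non-empty finite binary string $\xi$, in such a way that the prefixes of any infinite string give an admissible sequence. The term $j_n$ is given by the prefix of length $n+1$.

Suppose this has been done for strings of length at most $n$. Let $b_n$ be the largest of the constants $c_n$ of Lemma \ref{lem-lower} for the $2^n$ strings of length $n$. We treat the strings $\xi$ of length $n+1$ in lexicographic order. We take $j=j(\xi)$ large enough for admissibility, and so that
\[ Cj^2(2/3)^j\,nb_n\le\tfrac14\qquad\text{and}\qquad j\ge4C\,j(\zeta)^2\,6^{j(\zeta)} \]
for all earlier strings $\zeta$ of length $n+1$.

Let $\bj$ and $\bj'$ come from two distinct infinite strings, the first being lexicographically smaller. For all large $n$, Proposition \ref{prop-upper} (with $j=j_n$) and Lemma \ref{lem-lower} give
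\[ \log\gamma_\bj(nb_nj_n')\le\tfrac14j_n'+\tfrac14j_n'\qquad\text{and}\qquad\log\gamma_{\bj'}(b_nj_n')\ge j_n'\log2. \]
If $G(\bj)$ and $G(\bj')$ were quasi-isometric, there would be $K$ such that $\gamma_{\bj'}(R)\le K\gamma_\bj(KR)$ for all $R\ge1$. We would get $(\log2-\frac12)j_n'\le\log K$ for all large $n$, which is absurd.
\end{proof}

\section{Further properties of the groups \texorpdfstring{$G(\bj)$}{G(j)}}\label{sec-further}

\subsection{Locally finite subgroups}

\begin{prop}\label{prop-locfin}
Every countable locally finite group embeds in $G(\bj)$.
\end{prop}

\begin{proof}
Write the group as an increasing union of finite groups $L_k$, with $L_0=1$. Suppose that $L_k$ has been embedded in some $\Alt(\Omega_n)$ so that it acts freely on $\Omega_n$. Choose $m>n$ such that $2|L_{k+1}|$ divides $|\Omega_m|$; this is possible since $m!$ divides $|\Omega_m|$. The projection $\Omega_m\to\Omega_n$ is $\Sym(\Omega_n)$-equivariant, so $L_k$ acts freely on $\Omega_m$.

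Two free $L_k$-sets of the same cardinality are isomorphic. So this action extends to a free action of $L_{k+1}$ on $\Omega_m$. The latter has an even number of orbits, and hence it gives an embedding of $L_{k+1}$ in $\Alt(\Omega_m)$. By induction we obtain compatible embeddings of all the $L_k$ in $\bigcup_n\Alt(\Omega_n)\le G$.
\end{proof}

\subsection{Homological dimension}

\begin{prop}\label{prop-hd}
Over $\Q$, the group $G(\bj)$ has homological dimension one and cohomological dimension two.
\end{prop}

\begin{proof}
Let $\Omega=\Omega_n$ and $\varphi=\varphi_n$, and fix $k\in\Omega$. The group $H=\varphi(W_{\Omega\setminus\{k\}})$ is finite by Proposition \ref{prop-key}(a). For each crossing $s_\alpha$ involving $k$, let $H_\alpha\le H$ be the image of the subgroup generated by the crossings on pairs disjoint from $\alpha$, and amalgamate a copy of $H_\alpha\times C_2$ to $H$ along $H_\alpha$. The resulting group $V$ is the fundamental group of a finite tree of finite groups, so it is virtually free. No defining relation of $W(\Omega)$ involves two different crossings containing $k$. Therefore the restriction of $\varphi$ to $W(\Omega)$ factors through $V$, the crossing $s_\alpha$ being sent to the generator of its factor $C_2$.

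So $\Lambda_n$ has a finite index subgroup $\Lambda_n'=\Lambda_n\cap W(\Omega)$ such that $\Lambda_n'\to G$ factors through a virtually free group. Let $U$ be a $\Q G$-module and let $q\ge2$. Then $H_q(\Lambda_n';U)\to H_q(G;U)$ is zero. The map $H_q(\Lambda_n';U)\to H_q(\Lambda_n;U)$ is onto by transfer, so $H_q(\Lambda_n;U)\to H_q(G;U)$ is zero as well. Homology commutes with direct limits, hence $H_q(G;U)=0$ and $\mathrm{hd}_\Q G\le1$.

Every countable group satisfies $\mathrm{cd}_\Q\le\mathrm{hd}_\Q+1$ \cite[Theorem 4.6]{Bie}. A finitely generated group with $\mathrm{cd}_\Q\le1$ is virtually free \cite{Dun}, which $G$ is not. Thus $\mathrm{cd}_\Q G=2$ and $\mathrm{hd}_\Q G=1$.
\end{proof}

\subsection{Proofs of the results}

\begin{proof}[Proof of Theorem \ref{thm-main} and Corollary \ref{cor-main}]
Any group $G(\bj)$ has the required properties, by Theorem \ref{thm-simple}, Theorem \ref{thm-asdim} and Corollary \ref{cor-growth}.
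\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-many}]
We have just seen that every $G(\bj)$ satisfies (a) and (b). It satisfies (c) and (d) by Propositions \ref{prop-locfin} and \ref{prop-hd}. Proposition \ref{prop-continuum} provides continuum many pairwise non-quasi-isometric groups among them.
\end{proof}

\subsection{Final remark}

The construction gives dimension exactly one, because a single idle strand is enough to force finiteness. It would be interesting to know whether every integer $d\ge2$ is the asymptotic dimension of a finitely generated simple amenable group. More generally, one may ask whether every countable amenable group of finite asymptotic dimension embeds in a finitely generated simple group with the same two properties.

\end{document}
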